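\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\RHom}{RHom}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\title{The homology of braid groups and the error term\\
for moments of quadratic $L$--functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

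\begin{abstract}
We prove the conjectured asymptotic formula for the $r$-th moment of the
quadratic Dirichlet $L$--functions with conductor of degree $n$ over $\F_q[t]$,
with error term $O(q^{(3/4+\varepsilon)n})$, for every $r$ and every odd
$q>16^r$. The exponent $3/4$ is the one predicted by Diaconu and Twiss, and for
$r=3$ it is known to be best possible. The exponent previously available for
general $r$ was larger than $23/24$.

The proof bounds the twisted homology of the braid groups by degenerating a
quantum shuffle algebra to a product of divided power algebras, one for each
Lyndon word.
\end{abstract}

\section{Introduction}

Let $q$ be an odd prime power and let $\cH_n$ be the set of monic squarefree
polynomials of degree $n$ in $\F_q[t]$. To $f\in\cH_n$ one attaches the quadratic
character $\chi_f=\left(\frac{f}{\cdot}\right)$ and the function
$L(s,\chi_f)=\sum_a\chi_f(a)|a|^{-s}$, where $a$ runs over the monic polynomials
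and $|a|=q^{\deg a}$. We are concerned with the moments
$$
M_r(n)=\sum_{f\in\cH_n}L(\tfrac12,\chi_f)^r
$$
for fixed $q$ and large $n$. The recipe of Conrey, Farmer, Keating, Rubinstein
and Snaith \cite{cfkrs} was worked out for this family by Andrade and Keating
\cite{ak} (see Rubinstein and Wu \cite{rw} for even $n$). It predicts a main term
$q^nQ_r(n)$, where $Q_r$ is an explicit polynomial of degree $r(r+1)/2$ that
depends on $q$ and on the parity of $n$. In \cite{dt} Diaconu and Twiss refine
the prediction by further terms of size $q^{3n/4},q^{2n/3},\dots$, up to powers
of $n$. The first case of their conjecture is
\begin{equation}\label{e:dt}
M_r(n)=q^nQ_r(n)+O(q^{(3/4+\varepsilon)n}).
\end{equation}

The low moments are accessible by analytic methods. Florea obtains the first
three with a power saving in \cite{fl1} and \cite{fl2}, and the leading terms of
the fourth in \cite{fl3}. In \cite{dia} Diaconu proves, for $q\equiv1\bmod4$,
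that the third moment does have a term of size $q^{3n/4}$.

For general $r$ the known approach is topological. In \cite{bdpw} Bergstr\"om,
Diaconu, Petersen and Westerland compute the stable homology of the braid groups
with symplectic coefficients and show that it accounts for $Q_r$. In \cite{mppr}
Miller, Patzt, Petersen and Randal-Williams prove a stable range of slope $1/12$,
uniform in the coefficients. Together these papers give the main term with an
error $O(q^{\theta n})$, where $\theta=\frac{23}{24}+(r+1)\log_q2$; this is a
saving for $q>2^{24(r+1)}$. Wang \cite{wang} extends the method to ratios. To our
knowledge \eqref{e:dt} was not known for any $r\geq5$ and any $q$.

In \cite{cal} Callegaro, developing an idea of Markaryan \cite{mar}, computes the
homology of the braid groups with coefficients in the determinant of the Burau
representation. He identifies the relevant complex with the standard complex of
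a quantum divided power algebra, and at a root of unity he splits this algebra
into polynomial and truncated polynomial factors. Ellenberg, Tran and Westerland
\cite{etw} extend the identification to arbitrary braided vector spaces, where a
quantum shuffle algebra appears, and Hoang \cite{hoang} extends it to punctured
planes. Ma \cite{ma} uses the same complex to get vanishing lines, and hence
cancellation in arithmetic sums whose homology vanishes in a linear range.

In this paper we carry the splitting over from the determinant to tensor powers
of the whole exterior algebra of the Burau representation. These coefficients
govern the moments. Their shuffle algebra degenerates to a product of divided
power algebras indexed by Lyndon words, and a word of length $L$ can contribute at
most $q^{(1/2+1/2L)n}$. The words of length one give the main term. We remove
them by an iterated mapping cone on which Frobenius acts, and the words of length
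two then give the exponent $3/4$. The main result, for shifted moments, is
Theorem \ref{t:main}. At the central point it reads as follows.

\medskip
\noindent\textbf{Corollary \ref{c:central}.}
\textsl{Let $r\geq1$, let $q>4^r$ be odd and put
$\theta=\max(\frac34,\frac12+r\log_q2)$. Then
$$
M_r(n)=q^nQ_r(n)+O_{q,r,\varepsilon}(q^{(\theta+\varepsilon)n}).
$$
In particular \eqref{e:dt} holds for every odd $q>16^r$.}
\medskip

We do not treat small $q$, and we do not extract the lower order terms of
\cite{dt}. The proof does not use the theorems of \cite{bdpw} and \cite{mppr},
but it borrows several ideas. The use of Lyndon words goes back to Radford
\cite{rad} and, in the braided setting, to Kharchenko \cite{kh} and Ufer
\cite{ufer}. Degeneration to a skew polynomial ring is used to study cohomology
in \cite{mpsw}. Proposition \ref{p:line} is modelled on the vanishing lines of
Miller and Wilkerson \cite{mw} for the Steenrod algebra. Stabilization maps that
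commute with Frobenius are constructed in \cite{bdpw}; we need $2^r$ of them that
also commute with each other, and we place them at different punctures.

\section{Notation and definitions}

Vector spaces are over $\Q$ unless we say otherwise. For $\zeta=\pm1$ let
$\Gamma(\zeta)$ be the algebra with basis $\gamma_0,\gamma_1,\dots$ and product
$\gamma_i\gamma_j=\qbin{i+j}{i}_\zeta\gamma_{i+j}$, where the coefficient is the
Gaussian binomial evaluated at $\zeta$. We need two cases of the splitting
mentioned above.

\begin{lem}[\cite{mar,cal}]\label{l:gamma}
$\Gamma(1)=\Q[\gamma_1]$ and
$\Gamma(-1)=\Q[\gamma_1]/(\gamma_1^2)\otimes\Q[\gamma_2]$.
\end{lem}

The braid group $\Br(n)$ acts on $\Q^n$ by the unreduced Burau representation at
$-1$: a standard generator replaces two adjacent coordinates $(\xi,\eta)$ by
$(2\xi-\eta,\xi)$. This is the first cohomology of a disc with $n$ punctures,
relative to an arc of the boundary, with coefficients in the rank one local
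system that has monodromy $-1$ at each puncture.

Fix $r\geq1$ and let $M=\Lambda(\Q^r)$, with its monomial basis $x_I$,
$I\subset\{1,\dots,r\}$. Then $\Br(n)$ acts on
$$
M^{\otimes n}=\Lambda(\Q^n\otimes\Q^r)=\Lambda(\Q^n)^{\otimes r}.
$$
A generator acts on two adjacent factors $M$ by the map
\begin{equation}\label{e:c}
c(x_I\otimes x_J)=\pm\,x_J\otimes x_I+
\sum_{\emptyset\neq B\subset I\setminus J}\pm2^{|B|}\,
x_{J\cup B}\otimes x_{I\setminus B}.
\end{equation}
We have $c(x_I\otimes x_I)=x_I\otimes x_I$. The transposed matrix $c^t$ is again
of the form \eqref{e:c}.

The \emph{shuffle algebra} $S$ has as a basis the words in the letters $x_I$, and
it is graded by length. Its product is
$$
w*w'=\sum_\tau\operatorname{sgn}(\tau)\,\widetilde\tau(ww').
$$
Here $\tau$ runs over the shuffles of $w$ and $w'$, the braid $\widetilde\tau$ is
the positive lift of $\tau$, and the generators act through $c^t$. Let
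$A=\RHom_S(\Q,\Q)$ be the graded dual of the normalized standard complex of $S$,
with the concatenation product. A chain or cochain of internal degree $n$ with
$e$ tensor factors is said to have \emph{degree} $n$ and \emph{dimension}
$d=n-e$. We use the same terms for $\Tor_e$ in internal degree $n$.

\begin{teo}[\cite{sal,mar,etw}]\label{t:etw}
The degree $n$ part of $A$, graded by dimension, is the cellular chain complex of
the Salvetti complex of $\Br(n)$ with coefficients in $M^{\otimes n}$. The product
of $A$ is induced by juxtaposition of braids. In particular
$H_d(A)=\bigoplus_nH_d(\Br(n);M^{\otimes n})$.
\end{teo}

For a vector space $X$ graded by degree and dimension we put
$$
P(X)=\sum_{n,d}\dim_\Q X_{n,d}\;u^nv^d ,
$$
and we compare such series coefficient by coefficient. A pair of positive reals
$(u,v)$ is \emph{admissible} if
$$
v<1,\qquad 2^ruv<1,\qquad u^2v<1.
$$

\section{The shuffle algebra and some lemmas}

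Choose a total order of the letters such that $x_{J'}<x_J$ whenever
$J'\supsetneq J$, and order the words lexicographically. Every word is uniquely a
non-increasing product of Lyndon words. Two words of the same length compare as
their sequences of Lyndon factors do (see \cite{reut} and \cite{kh}). Write
$w\vee w'$ for the word whose Lyndon factors are those of $w$ and of $w'$
together.

\begin{lem}\label{l:lyndon}
There are signs $\zeta_\lambda=\pm1$, indexed by the Lyndon words and equal to
$-1$ on the letters, with the following property. If $\lambda$ occurs $i_\lambda$
times in the factorization of $w$ and $i'_\lambda$ times in that of $w'$, then
$$
w*w'=\pm\prod_\lambda\qbin{i_\lambda+i'_\lambda}{i_\lambda}_{\zeta_\lambda}
\,(w\vee w')+\text{smaller words}.
$$
\end{lem}

\begin{proof}
Perform a shuffle $\widetilde\tau$ by moving the letters of $w'$ to the left, one
after the other. If we take the first term of \eqref{e:c} at every crossing we get
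the shuffled word, up to sign. Otherwise, consider the first letter of $w'$ for
which another term is taken. It reaches its place as a strictly smaller letter.
The letters to its left are those of the shuffled word, and later moves affect
neither them nor it. So we get a word smaller than the shuffled word.

By Radford's theorem (\cite{rad}, \cite[Theorem 6.1]{reut}) the ordinary shuffle
product of the Lyndon factors of $w$ is $(\prod i_\lambda!)\,w$ plus smaller words.
Hence the largest shuffle of $w$ and $w'$ is $w\vee w'$, and it arises
$\prod\binom{i_\lambda+i'_\lambda}{i_\lambda}$ times. So it arises only from the
shuffles that interleave whole Lyndon factors. Let $\zeta_\lambda$ be the sign
produced when one copy of $\lambda$ crosses another, including the sign of the
permutation. Summing over these shuffles gives the formula.
\end{proof}

The proof also shows that $\vee$ is strictly increasing in each variable on words
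of given length. Hence the order of the words is a multiplicative filtration of
$S$, and $\gr S$ is the tensor product of the algebras $\Gamma(\zeta_\lambda)$,
twisted by signs.

Call \emph{basic} the Lyndon words and the words $\lambda\lambda$ with
$\zeta_\lambda=-1$. Call \emph{odd} the Lyndon words with $\zeta_\lambda=-1$. By
Lemma \ref{l:gamma}, $\gr S$ is generated by the basic words, and its only
relations say that they commute up to sign and that the odd ones have square zero.

We order the basic words by putting $\lambda\lambda$ immediately after $\lambda$.
Every word is uniquely a non-increasing product of basic words in which no odd
word is repeated. For $\alpha$ basic, let $K_\alpha$ (resp.\ $K_\alpha^-$) be the
span of the words whose basic factors are all $\leq\alpha$ (resp.\ $<\alpha$).

\begin{lem}\label{l:tower}
The spaces $K^-=K_\alpha^-$ and $K=K_\alpha$ are subalgebras of $S$, and $S$ is
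free over them on either side. The algebra $K$ is free over $K^-$ on either side.
A basis is $1,\alpha$ if $\alpha$ is odd, and $1,\alpha,\alpha*\alpha,\dots$
otherwise. Moreover $K^-+K^-*\alpha=K^-+\alpha*K^-$.
\end{lem}

\begin{proof}
Let $\alpha$ be $\lambda$ or $\lambda\lambda$, with $\lambda$ a Lyndon word. Let
$F_j$ be spanned by the words $\lambda^iw$ where $i\leq j$ and all Lyndon factors
of $w$ are smaller than $\lambda$. In each length these words form an initial
segment. So by Lemma \ref{l:lyndon} both $F_0$ and $\bigcup F_j$ are subalgebras,
and
$$
F_j=\bigoplus_{i\leq j}\lambda^i*F_0=\bigoplus_{i\leq j}F_0*\lambda^i .
$$
If $\zeta_\lambda=1$ we may replace the word $\lambda^i$ by the $i$-th power of
$\lambda$ in $S$. If $\zeta_\lambda=-1$ then $\lambda*\lambda\in F_1$, so $F_1$ is
a subalgebra. In this case Lemmas \ref{l:gamma} and \ref{l:lyndon} show that
$F_{2j+1}$ is free over $F_1$, on either side, on the powers of $\lambda\lambda$
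with exponent at most $j$. This proves the claims on $K^-\subset K$. The same two
lemmas show that the words whose basic factors lie outside $K$ (resp.\ $K^-$) form
a basis of $S$ over $K$ (resp.\ $K^-$).
\end{proof}

Let $y_I\in H_0(\Br(2);M^{\otimes2})$ be the class of $x_I\otimes x_I$. Let
$e_1,e_2$ be the basis of $\Q^2$, and put $\delta=e_1+e_2$ and
$\omega=e_1\wedge e_2$. The generator $\sigma$ of $\Br(2)$ fixes $1$, $\delta$ and
$\omega$, and $\delta=(\sigma-1)e_1$. So for
$a_1,\dots,a_r\in\{1,\delta,\omega\}$ we have, in $H_0(\Br(2);M^{\otimes2})$,
\begin{equation}\label{e:delta}
[a_1\otimes\cdots\otimes a_r]=
\begin{cases}
0&\text{if some }a_i=\delta,\\
\pm y_I,\quad I=\{i:a_i=\omega\},&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lem}\label{l:fg}
The classes $y_I$ are central in $H_*(A)$, and each $H_d(A)$ is a finitely
generated module over the polynomial ring $\Q[y]$ in these $2^r$ classes.
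\end{lem}

\begin{proof}
The two juxtapositions $\Br(n)\times\Br(2)\to\Br(n+2)$ are conjugate by the braid
that carries $n$ strands across two. This braid acts by
$$
(w,\xi,\eta)\mapsto\bigl((-1)^n\xi+\varphi(w),\,(-1)^n\eta+\varphi(w),\,w\bigr),
$$
where $\varphi$ is an invariant linear form on $\Q^n$. On the exterior algebra it
fixes $m\wedge\omega$ and sends $m$ to $m+\delta\wedge\iota_\varphi m$, for
$m\in\Lambda(\Q^n)$. The contraction $\iota_\varphi$ is equivariant, so for
$x\in H_*(A)$ the difference $xy_I-y_Ix$ is a sum of products whose first factor
vanishes by \eqref{e:delta}.

The filtration of $S$ induces a multiplicative filtration of $A$, finite in each
degree. So $\gr H_d(A)$ is a subquotient, as a $\Q[y]$--module, of the part of
dimension $d$ of the cohomology of $\gr S$. This cohomology is the quadratic dual
algebra. It is generated by one class for each basic word; these classes commute
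up to sign, and a word of length $L$ gives a class of dimension $L-1$. There are
finitely many generators of each dimension, and the squares of those of dimension
$0$ are the $y_I$. Since $\Q[y]$ is noetherian, the claim follows.
\end{proof}

The next statement says that once the words of length one have been removed from a
module, in whatever way, its size is controlled by the longer words.

\begin{prop}\label{p:line}
Let $\cN$ be a differential bigraded $A$--module that is obtained from shifts of
$A$ by finitely many mapping cones. Suppose that $H_d(\cN)$, summed over all
degrees, is a finite dimensional vector space for each $d$. Then $P(H_*(\cN))$
converges at every admissible $(u,v)$.
\end{prop}

\begin{proof}
The functor $\RHom_S(-,\Q)$ is fully faithful on the triangulated category
generated by the shifts of $\Q$, and it sends $\Q$ to $A$. So
$\cN\simeq\RHom_S(N,\Q)$ for a bounded complex $N$ of finite dimensional graded
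$S$--modules. We write them as right modules; Lemma \ref{l:tower} holds on both
sides. For a subalgebra $K$ put $T(K)=\Tor^K(N,\Q)$. Then $T(S)$ is dual to
$H_*(\cN)$. We compare $T(K)$ with $T(K^-)$ when $K=K_\alpha$ and $\alpha$ has
length $L$. Put $U=K\otimes_{K^-}\Q$ and $s_L=u^Lv^{L-1}$.

(i) Suppose that $\alpha$ is not odd. By Lemma \ref{l:tower} right multiplication
by $\alpha$ is well defined on $U$ and gives an exact sequence
$0\to U(-L)\to U\to\Q\to0$. Hence
$$
P(T(K))\leq(1+s_L)\,P(T(K^-)).
$$

(ii) Suppose that $\alpha$ is odd. The exact sequence $0\to\Q(-L)\to U\to\Q\to0$
has a connecting map $\partial\colon T(K)\to T(K)$, which lowers the degree by $L$
and the dimension by $L-1$. Its kernel is a quotient of $T(K^-)$. Filtering by the
kernels of the powers of $\partial$ we get
$$
P(T(K))\leq(1+s_L+s_L^2+\cdots)\,P(T(K^-)).
$$
If $\partial$ is nilpotent, finitely many terms of the geometric series suffice.

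(iii) Suppose that $\alpha$ is a letter. We claim that $\partial$ is nilpotent.

First, $T(K)$ is finite in each dimension. Indeed, a minimal free resolution of
$N$ over $S$ has finitely many generators in each dimension, and these dimensions
are bounded below. It is also a free resolution over $K$, and a basis element of
$S$ over $K$ of length $j$ raises the dimension by $j$.

Now let $\Omega$ be the kernel of the multiplication $K\otimes_{K^-}K\to K$. It is
a bimodule, free on either side on one generator of degree $1$. Tensoring with $N$
we get a morphism $N\to N\otimes_K\Omega[1]$ in the derived category of $K$, and
this morphism induces $\partial$. Its $a$-th iterate is a morphism
$$
N\to N\otimes_K\Omega^{\otimes a}[a].
$$
The composition factors of the target are those of $N$, with the internal and the
homological degree both raised by $a$. So they lie in a finite set of dimensions
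that does not depend on $a$, and their degrees tend to infinity with $a$.
Morphisms from $N$ to such a factor are dual to the corresponding component of
$T(K)$, which is zero for large $a$. So the iterate is zero for large $a$.

In a bounded range of degrees only finitely many basic words matter, so we may
apply (i)--(iii) successively, from the subalgebra $\Q$ up to $S$. There are at
most $2^{rL}$ basic words of length $L$. We get
$$
P(T(S))\leq\Pi(u,v)\prod_{L\geq2}(1-s_L)^{-2^{rL}}
$$
for a Laurent polynomial $\Pi$. If $(u,v)$ is admissible, then
$s_L=(uv)^{L-2}u^2v<1$ for $L\geq2$ and $\sum2^{rL}s_L<\infty$.
\end{proof}

\section{Computations and results}

Put $k=2^r$ and number the subsets of $\{1,\dots,r\}$ as $I_1,\dots,I_k$. Fix
distinct points $t_1,\dots,t_k$ of the affine line, a monic divisor $h$ of
$\prod(t-t_j)$ and a subset $\Psi\subset\{1,\dots,k\}$. We work first over $\C$.

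Let $Y_m$ be the space of monic squarefree polynomials $b$ of degree $m$ such that
$b(t_j)\neq0$ for all $j$. Let $\cK_b$ be the rank one local system defined by
$\sqrt{hb}$ on the complement of the roots of $b$ and of the $t_j$. For
$1\leq i\leq r$ put
$$
V_i(b)=H^1\bigl(\mathbb{A}^1\setminus(\{b=0\}\cup\{t_j:i\in I_j\});\,\cK_b\bigr),
$$
where $\cK_b$ is extended by zero over the points $t_j$ with $i\notin I_j$. These
spaces form local systems on $Y_m$. Let $\psi$ be the rank one local system on
$Y_m$ defined by the square root of $\prod_{j\in\Psi}b(t_j)$, and put
$$
\cL=\psi\otimes\Lambda(V_1)\otimes\cdots\otimes\Lambda(V_r).
$$
The exterior degrees give $\cL$ a \emph{multidegree}
$\mathbf a=(a_1,\dots,a_r)$.

Choose disjoint closed discs $D_j$ centred at the $t_j$, and a pair of points in
the interior of each $D_j\setminus\{t_j\}$. Suppose that $b$ has no root in $D_j$,
and add the $j$-th pair to its roots. This changes neither $\psi$ nor the
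restriction of $\cK_b$ to the outside of $D_j$. Excision gives exact sequences
\begin{align}
0\to V_i^\old\to V_i^\new\to E_i\to0&\qquad\text{if }i\notin I_j,\label{e:sub}\\
0\to E_i\to V_i^\new\to V_i^\old\to0&\qquad\text{if }i\in I_j.\label{e:quot}
\end{align}
In \eqref{e:sub} the old classes are those which vanish on $D_j$. In
\eqref{e:quot} the projection is the restriction to the outside of $D_j$. In both
cases $E_i$ is a cohomology group of the punctured disc and has rank $2$. The
motions of the roots outside $D_j$ act on it by $\pm1$, so $\det E_i$ is trivial.

For $i\notin I_j$ we use the inclusion
$\Lambda(V_i^\old)\subset\Lambda(V_i^\new)$. For $i\in I_j$ we lift an element of
$\Lambda(V_i^\old)$ and multiply it by a generator of $\det E_i$. Together these
define a map
\begin{equation}\label{e:stab}
\cL^\old\to\cL^\new,
\end{equation}
which raises $a_i$ by $2$ for $i\in I_j$. The maps for different $j$ commute,
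since the discs are disjoint.

For $J\subset\{1,\dots,k\}$ let $Y_m^J\subset Y_m$ consist of the configurations
that meet $D_j$ exactly in the $j$-th pair, for all $j\in J$. Forgetting these
pairs is a homotopy equivalence $Y_m^J\to Y_{m-2|J|}$, along which we pull back
$\cL$. The inclusions and the maps \eqref{e:stab} make $J\mapsto C_*(Y_m^J;\cL)$ a
commutative cube of chain complexes. For $m>2k$ let $\cC_m$ be its total complex,
in which the vertex $J$ is shifted up by $|J|$. We give $H_d(\cC_m)$ degree $m$
and dimension $d$.

\begin{prop}\label{p:cube}
The series $P(\bigoplus_mH_*(\cC_m))$ converges at every admissible $(u,v)$.
\end{prop}

\begin{proof}
After a homeomorphism we may suppose that the configurations lie in the lower half
plane, that $t_j=-j\sqrt{-1}$, and that the discs have radius $1/3$. We may also
suppose that the $j$-th pair lies to the left of $t_j$ on the same horizontal line.

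(i) \emph{Adding a base point.} The system $\cK_b$ is trivial along the real axis,
uniformly in $b$. Define $\widetilde V_i$ like $V_i$, using the closed lower half
plane relative to the real axis. It is an extension of $V_i$ by a trivial line,
and \eqref{e:sub} and \eqref{e:quot} hold for it for all $m\geq0$. Exterior
multiplication by the trivial line gives a resolution
$$
\cdots\to\Lambda(\widetilde V_i)\to\Lambda(\widetilde V_i)\to\Lambda(V_i)\to0
$$
compatible with \eqref{e:stab}. So we may replace every $V_i$ by $\widetilde V_i$,
at the cost of a factor $(1-v)^{-r}$.

(ii) \emph{Cutting the plane.} Draw a horizontal slit from each $t_j$ to the
right. The complement $X$ of the slits in the open half plane is simply connected.
Filter the cube by the open sets of configurations with at most $s$ points on the
slits. The configurations with exactly $s_j$ points on the $j$-th slit, where
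$\sum s_j=s$, form a submanifold of codimension $s$ with trivial normal bundle.
Its Thom isomorphism is induced by placing $s$ points on short vertical segments
across the slits, away from the discs. This commutes with the maps of the cube. So
the corresponding graded piece is the cube of configurations in $X$, with $s$
additional fixed branch points, shifted by $s$ in degree and in dimension.

Restrict the classes of $\widetilde V_i$ to the complement of the parts of the
slits that begin at the additional points. This maps $\widetilde V_i$ onto the
system defined without those points, compatibly with the cube. The kernel is a
trivial system of rank $s$, because no point moving in $X$ can go round a point of
a slit. For the same reason $\psi$ is trivial on configurations in $X$. Let $\cN$
be the sum over $m\geq0$ of the total complexes of the cubes of configurations in
$X$ with no additional points. Then our graded piece is filtered by $2^{rs}$
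shifted copies of $\cN$. Summing over $s_1,\dots,s_k$ we get
\begin{equation}\label{e:cut}
P\Bigl(\bigoplus_mH_*(\cC_m)\Bigr)\leq
(1-v)^{-r}(1-2^ruv)^{-k}\,P(H_*(\cN)).
\end{equation}

(iii) \emph{The module structure.} Configurations in vertical half strips of
variable width form a monoid under juxtaposition. It acts on the configurations in
$X$ by insertion on the left; to make the action strict, we record with each
configuration a vertical line that lies to the left of it and of the discs. By the
Mayer--Vietoris sequence, inserting $n$ points replaces $\widetilde V_i$ by
$\Q^n\oplus\widetilde V_i$, where $\Q^n$ is the Burau representation. So $\cN$ is
a module over the chain algebra of the monoid with coefficients $M^{\otimes n}$,
and the maps of the cube are linear. By Theorem \ref{t:etw} this algebra is
quasi-isomorphic to $A$.

The domain of the configurations at each vertex is an open disc. Hence each vertex
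is quasi-isomorphic to a shift of the free module $A\otimes Z$, where
$Z=\bigotimes_i\Lambda(\widetilde V_i(1))$ is the fibre at the empty
configuration. Thus $\cN$ is obtained from shifts of $A$ by finitely many mapping
cones.

(iv) \emph{The edges.} In homology an edge in the direction $j$ is determined by a
map $Z\to H_0(\Br(2);M^{\otimes2})\otimes Z$. To compute it, slide the $j$-th pair
horizontally to the left. This identifies $\widetilde V_i^\new$ with
$\Q^2\oplus\widetilde V_i^\old$. The second projection is the restriction to the
complement of the ray swept by the pair. The form $\xi-\eta$ on $\Q^2$ is the
evaluation on a circle round the pair, and $(\delta,0)$ is a multiple of the class
dual to the segment that joins the pair.

If $i\notin I_j$, the old classes vanish on that circle, so the inclusion
\eqref{e:sub} has the form $x\mapsto(\varphi(x)\delta,x)$. If $i\in I_j$, the
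projection \eqref{e:quot} kills $(\delta,0)$ and is the identity on the second
summand. So $\det E_i$ is generated by $\omega+\delta\wedge x_0$ for some
$x_0\in\widetilde V_i^\old$. By \eqref{e:delta} all the terms that contain
$\delta$ vanish in homology. Therefore the edge is multiplication by $y_{I_j}$ on
$H_*(A)\otimes Z$, up to an automorphism of $Z$.

It follows that $H_*(\cN)$ becomes zero when any one of the $y_I$ is inverted. By
Lemma \ref{l:fg} each $H_d(\cN)$ is finitely generated over $\Q[y]$, so it is a
finite dimensional vector space. Proposition \ref{p:line} and \eqref{e:cut}
complete the proof.
\end{proof}

Now let $q\geq k$ be odd and let $t_1,\dots,t_k$ be distinct elements of $\F_q$.
Lift them to the ring $W$ of Witt vectors of $\F_q$, and embed $W$ in $\C$. Then
$Y_m$ is defined over $W$, and the definitions above give lisse $\Q_\ell$--sheaves
$V_i$, $\psi$ and $\cL$ on it, for a prime $\ell\nmid q$. We write $F$ for the
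geometric Frobenius. The next lemma is proved in the Appendix.

\begin{lem}\label{l:frob}
Let $m\geq5k$. Filter $\cC_m\otimes\Q_\ell$ by $|J|$. The resulting spectral
sequence and its abutment carry an automorphism that preserves the multidegree.
The $d$-th homology of the vertex $J$, with this automorphism, is isomorphic to
$$
H_c^{2m'-d}(Y_{m'}\otimes\overline\F_q;\cL)\Bigl(m'-\sum_{j\in J}|I_j|\Bigr),
\qquad m'=m-2|J|,
$$
with the action of $F$.
\end{lem}

Write $n=2g+1+\nu$ with $\nu\in\{0,1\}$. For $f\in\cH_n$ define $\Lambda_f$ by
$$
L(s,\chi_f)=(1-q^{-1/2}z)^\nu\Lambda_f(z),\qquad z=q^{1/2-s}.
$$
Then $\Lambda_f(z)$ is the determinant of $1-q^{-1/2}zF$ on the first cohomology
of the smooth projective curve $y^2=f(t)$. It is a polynomial of degree $2g$, and
$\Lambda_f(z)=z^{2g}\Lambda_f(1/z)$. Fix $\nu$. For $z=(z_1,\dots,z_r)$ put
$z_I=\prod_{i\in I}z_i$ and
$$
\mu_g(z)=\frac1{|\cH_n|}\sum_{f\in\cH_n}\prod_{i=1}^r\Lambda_f(z_i).
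$$
Define polynomials $G_g(z)$ by
\begin{equation}\label{e:G}
G(w,z)=\sum_{g\geq0}G_g(z)w^g=\prod_I(1-wz_I^2)\cdot\sum_{g\geq0}\mu_g(z)w^g .
\end{equation}
From now on $\theta=\max(\frac34,\frac12+r\log_q2)$, and the implied constants
may depend on $q$, $r$ and $\varepsilon$.

\begin{prop}\label{p:rec}
Uniformly for $|z_1|=\dots=|z_r|=1$ we have
$G_g(z)=O(q^{(\theta-1+\varepsilon)n})$.
\end{prop}

\begin{proof}
Put
$$
T_m(z)=q^{-m}\sum_{b\in Y_m(\F_q)}\psi(b)\prod_{i=1}^r
\det\bigl(1-q^{-1/2}z_iF\mid V_i(b)\bigr).
$$
Here $\psi(b)=\prod_{j\in\Psi}\chi(b(t_j))$, where $\chi$ is the quadratic
character of $\F_q$. The trace formula and Lemma \ref{l:frob} give
\begin{equation}\label{e:trace}
\sum_J(-1)^{|J|}\Bigl(\prod_{j\in J}z_{I_j}^2\Bigr)T_{m-2|J|}(z)
=\sum_{d,\mathbf a}(-1)^d(-q^{-1/2}z)^{\mathbf a}\,
\operatorname{tr}\bigl(F\mid H_d(\cC_m)_{\mathbf a}\bigr).
\end{equation}

Let $f=hb$. The sheaf $V_i$ has a filtration in which one graded piece is the
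first cohomology of the curve $y^2=f(t)$, and the others have rank one. Each $t_j$
with $h(t_j)\neq0$ gives one of them. Its eigenvalue is $q\chi(f(t_j))$ if
$i\in I_j$, and $\chi(f(t_j))$ otherwise. If $\deg f$ is even there is one more,
with eigenvalue $q$. So the part of $\cL$ of multidegree $\mathbf a$ has weights
at most $|\mathbf a|+r(k+1)$. By Deligne's bound \cite{weil2} and Lemma
\ref{l:frob}, the eigenvalues of $F$ on $H_d(\cC_m)_{\mathbf a}$ have weights at
most $|\mathbf a|-d+r(k+1)+k$. Hence the right side of \eqref{e:trace} is
$$
O\Bigl(\sum_dq^{-d/2}\dim_\Q H_d(\cC_m)\Bigr).
$$
The pair $u=q^{1-\theta-\varepsilon}$, $v=q^{-1/2}$ is admissible. By Proposition
\ref{p:cube} this sum is therefore $O(q^{(\theta-1+\varepsilon)m})$.

Every $f\in\cH_n$ is uniquely a product $hb$ with $h\mid\prod(t-t_j)$ and
$b\in Y_{n-\deg h}(\F_q)$. The product of determinants in $T_m$ equals
$\Phi\cdot\prod_i\Lambda_f(z_i)$, where $\Phi$ is a product of at most $r(k+1)$
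factors $1\pm q^{\pm1/2}z_i$. So $\Phi$ is bounded away from zero. It depends only
on $z$, $\nu$, $h$ and the signs $\chi(b(t_j))$. As a function of these signs,
$1/\Phi$ is a linear combination of the characters $\psi$, with bounded
coefficients that do not depend on $g$. Take the corresponding combination of the
identities \eqref{e:trace} and sum over $h$. Since $|\cH_n|=(1-q^{-1})q^n$ for
$n\geq2$, the left side becomes $(1-q^{-1})G_g(z)$ for all large $g$.
\end{proof}

\section{Main Result}

We recall the conjectured main term \cite{cfkrs,ak,rw}. For $|z_i|<1$ put
$$
R(z)=\prod_{i=1}^r(1-q^{-1/2}z_i)^{-\nu}\prod_\pi\frac{|\pi|}{|\pi|+1}
\Biggl(\frac1{|\pi|}+\frac12\sum_\pm\prod_{i=1}^r
\Bigl(1\pm\frac{z_i^{\deg\pi}}{|\pi|^{1/2}}\Bigr)^{-1}\Biggr),
$$
where $\pi$ runs over the monic irreducible polynomials. The function
$R(z)\prod_{i\leq j}(1-z_iz_j)$ extends holomorphically to $|z_i|<q^{1/4}$. Let
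$z^{(I)}$ be obtained from $z$ by inverting the coordinates $z_i$ with $i\in I$.

\begin{teo}\label{t:main}
Let $r\geq1$, let $q>4^r$ be odd and put $\theta=\max(\frac34,\frac12+r\log_q2)$.
Then for $n=2g+1+\nu$, uniformly for $|z_1|=\dots=|z_r|=1$,
$$
\sum_{f\in\cH_n}\prod_{i=1}^r\Lambda_f(z_i)
=|\cH_n|\sum_{I\subset\{1,\dots,r\}}z_I^{2g}R(z^{(I)})
+O_{q,r,\varepsilon}(q^{(\theta+\varepsilon)n}).
$$
The sum over $I$ is extended by continuity to the points where its terms have poles.
\end{teo}

\begin{proof}
We have $\theta<1$. Fix $\rho$ with $1<\rho<q^{2(1-\theta)}$. The polynomial $G_g$
has degree at most $2g$ in each variable. By Proposition \ref{p:rec} and the
maximum principle,
$$
G_g(z)=O\Bigl(q^{(\theta-1+\varepsilon)n}\prod_i\max(1,|z_i|)^{2g}\Bigr)
$$
for all $z$. So $G$ is holomorphic in a neighbourhood of the set $|w|\leq\rho$,
$|z_i|\leq1$.

First let $|z_i|<q^{-1/2}$ for all $i$, and let $z$ be so small that $w=1$ is the
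only zero of $\prod_I(1-wz_I^2)$ in $|w|\leq\rho$. Then \eqref{e:G} gives
$$
\lim_{g\to\infty}\mu_g(z)=G(1,z)\Big/\prod_{I\neq\emptyset}(1-z_I^2).
$$
On the other hand the Dirichlet series $L(s,\chi_f)$ converge absolutely here,
uniformly in $f$. For fixed $a$ the mean of $\chi_f(a)$ over $\cH_n$ tends to
$\prod_{\pi\mid a}|\pi|/(|\pi|+1)$ if $a$ is a square, and to $0$ otherwise; this
is read off from the generating function
$\prod_\pi(1+(\frac\pi a)x^{\deg\pi})$. So the limit is $R(z)$. By analytic
continuation
\begin{equation}\label{e:R}
R(z)=G(1,z)\Big/\prod_{I\neq\emptyset}(1-z_I^2)
\end{equation}
in a neighbourhood of the closed unit polydisc.

Now let $|z_i|=1$ for all $i$. We have
$$
\mu_g(z)=\frac1{2\pi\sqrt{-1}}\oint_{|w|=1/2}
\frac{G(w,z)}{\prod_I(1-wz_I^2)}\,\frac{dw}{w^{g+1}} .
$$
The same integral over $|w|=\rho$ is $O(\rho^{-g})$, uniformly in $z$. The
difference of the two integrals is continuous in $z$, so it is enough to compute
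it when the numbers $z_I^2$ are distinct. By \eqref{e:R} the pole $w=1$
contributes $R(z)$. By the functional equation of $\Lambda_f$, both factors on the
right of \eqref{e:G} are invariant under $(w,z)\mapsto(wz_I^2,z^{(I)})$. So the
pole $w=z_I^{-2}$ contributes $z_I^{2g}R(z^{(I)})$. Taking $\rho$ close to
$q^{2(1-\theta)}$ we get the Theorem.
\end{proof}

At $z=(1,\dots,1)$ the sum over $I$ is a polynomial in $g$. Multiplied by
$(1-q^{-1})(1-q^{-1/2})^{r\nu}$, it is by definition $Q_r(n)$. This gives the
statement announced in the Introduction.

\begin{cor}\label{c:central}
Let $r\geq1$, let $q>4^r$ be odd and put $\theta=\max(\frac34,\frac12+r\log_q2)$.
Then
$$
M_r(n)=q^nQ_r(n)+O_{q,r,\varepsilon}(q^{(\theta+\varepsilon)n}).
$$
In particular \eqref{e:dt} holds for every odd $q>16^r$.
\end{cor}

Table \ref{ta:1} compares the exponents for the fifth moment. A dash means that
the error term is not smaller than the main term.

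\begin{table}[htb]
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline
$\log_2q$ (approximately)&$12$&$16$&$20$&$200$&$\to\infty$\\
\hline
\cite{bdpw} with \cite{mppr}&--&--&--&$0.988$&$0.958$\\
\hline
Corollary \ref{c:central}&$0.917$&$0.813$&$0.750$&$0.750$&$0.750$\\
\hline
\end{tabular}
\caption{The exponent of $q^n$ in the error term for $r=5$}
\label{ta:1}
\end{table}

\begin{cor}
Let $r\geq3$, $q>16^r$ and $q\equiv1\bmod4$. Then the exponent $\theta=3/4$ in
Theorem \ref{t:main} cannot be lowered.
\end{cor}

\begin{proof}
Suppose that the Theorem holds with an exponent $\theta'<3/4$. The main term
contributes nothing to $G_g$ for $g\geq k$, so
$G_g=O(q^{(\theta'-1+\varepsilon)n})$ on the torus. By the maximum principle the
same bound holds at $z=(1,1,1,0,\dots,0)$. Then \eqref{e:G} shows that, for each
parity of $n$, $M_3(n)$ is $q^n$ times a polynomial in $n$ up to an error
$O(q^{(\theta'+\varepsilon)n})$. This contradicts the presence of a term of size
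$q^{3n/4}$, proved in \cite{dia}.
\end{proof}

\section*{Appendix}

We construct the action of Frobenius on the cube.

\begin{proof}[Proof of Lemma \ref{l:frob}]
Let $W_\Q$ be the fraction field of $W$. We use tangential specialization, as in
\cite[\S15]{del}. Let a smooth variety over $W_\Q$ be the complement of a divisor
with normal crossings, and let a stratum of the divisor be given together with
equations for the branches through it. A finite \'etale cover of the variety
extends over the stratum after we adjoin roots of these equations, by Abhyankar's
lemma, and it can then be restricted to the stratum. This functor is defined over
$W_\Q$. It is unchanged if the equations are multiplied by units equal to $1$ on
the stratum, and it is transitive for nested strata. Over $\C$ it is the pullback
along the map that pushes the stratum off in the direction in which the equations
are positive.

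(i) \emph{The groups.} Expand $b=\sum b_a(t-t_j)^a$. Where $b_2\neq0$, replace the
coordinates $b_0,b_1$ by $\epsilon_j,\epsilon_j'$, with
$$
b_1=b_2\epsilon_j,\qquad b_0=b_2\epsilon_j^2\epsilon_j' .
$$
In this chart the locus $\epsilon_j=\epsilon_j'=0$ contains $Y_{m-2}$ as an open
set, through $b=(t-t_j)^2b^\old$. Near it the two additional roots are
asymptotic to $t_j-\epsilon_j$ and $t_j-\epsilon_j\epsilon_j'$, and $Y_m$ is the
complement of $\epsilon_j\epsilon_j'=0$. So over $\C$ the specialization to this
stratum corresponds to adding a fixed pair of points near $t_j$.

For $m\geq5k$ the jets of order two at the points $t_j$ are independent
coordinates at every vertex of the cube, so we can do this at any set of punctures
at once. Multiplying $b$ by $(t-t_{j'})^2$ with $j'\neq j$ changes $\epsilon_j$
and $\epsilon_j'$ by units equal to $1$ on the stratum. A geometric point of
$Y_{m-2k}$ therefore gives a fibre functor at every vertex. By transitivity we get
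a commutative cube of arithmetic fundamental groups of the $Y_{m-2|J|}$ over
$W_\Q$. Its geometric part is the profinite completion of the cube of the groups
$\pi_1(Y_m^J)$.

(ii) \emph{The coefficients.} The system $\psi$ specializes to $\psi$. Indeed
$b(t_j)=b_2\epsilon_j^2\epsilon_j'$, where $b_2=b^\old(t_j)$ on the stratum, and
the other values $b(t_{j'})$ change by squares.

Let $i\notin I_j$. The sheaf $\cK_b$, extended by zero over the roots and over
$t_j$, is defined on the line over the whole chart. On the stratum it is the sheaf
attached to $b^\old$. At the other punctures and at infinity nothing degenerates.
By proper base change its first direct image is a constructible sheaf that equals
$V_i^\old$ on the stratum and $V_i^\new$ on $Y_m$. Its generization map is the
inclusion \eqref{e:sub}, which is therefore Galois equivariant. For $i\in I_j$ the
same argument applies to the Poincar\'e dual of $V_i$, and shows that the
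projection \eqref{e:quot} is equivariant.

The filtration of $V_i$ described in the proof of Proposition \ref{p:rec} exists
over $W$. With the Weil pairing it shows that $\det V_i$ is a Tate twist of the
system defined by the square root of $\prod_{h(t_j)\neq0}h(t_j)b(t_j)$. The twist
changes by $-1$ when the genus grows by one. Hence $\det E_i=\Q_\ell(-1)$. So the
maps \eqref{e:stab} are equivariant once the coefficients at the vertex $J$ are
twisted by $-\sum_{j\in J}|I_j|$.

(iii) \emph{The complexes.} Choose a lift of the geometric Frobenius to the
arithmetic fundamental group of $Y_{m-2k}$. Its images act compatibly on the
geometric fundamental groups and on the coefficients. So they act on the cube of
continuous cochain complexes with the dual coefficients. The spaces $Y_m^J$ are
aspherical. Their fundamental groups have subgroups of finite index that are
iterated extensions of finitely generated free groups, so they are good in the
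sense of Serre. Hence this cube is quasi-isomorphic to the dual of the cube that
defines $\cC_m\otimes\Q_\ell$. At each vertex we get the usual Galois action on
the \'etale cohomology of the geometric generic fibre.

Finally, the space of ordered configurations is a finite \'etale cover of $Y_{m'}$
and has a smooth compactification over $W$ whose boundary has relative normal
crossings. Lisse sheaves on it are tame, since $W_\Q$ has characteristic zero. So
the cohomology of the generic fibre is isomorphic to that of the special fibre,
compatibly with Frobenius and with the symmetric group
(\cite[Expos\'e XIII]{sga1}, \cite[Th.\ finitude, Appendice]{sga45}). Taking
invariants and applying Poincar\'e duality gives the stated description of the
vertices.
\end{proof}

\end{document}
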